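\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemA}{Lemma}
\renewcommand{\thelemA}{\Alph{lemA}}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\bD}{\mathbb D}
\newcommand{\bP}{\mathbb P}
\newcommand{\Chat}{\hat{\mathbb C}}
\newcommand{\Dom}{\mathbf D}
\newcommand{\tgt}{\mathfrak w}
\newcommand{\cD}{\mathcal D}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fU}{\mathfrak U}
\newcommand{\eps}{\varepsilon}
\newcommand{\SLE}{\mathrm{SLE}}
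\DeclareMathOperator{\Fol}{Fol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Large deviations of $\SLE_\infty$ variants\\ and of imaginary geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove large deviation principles (LDPs) as $\kappa\to\infty$ for chordal, radial, and whole-plane space-filling $\SLE_\kappa$, jointly with the Gaussian free field coupled to the curve. The curve is recorded through all of its hull boundaries, for all times, in the uniform metric modulo reparameterization. The rate is finite exactly when these boundaries form a foliation by flow lines of a field of finite Dirichlet energy, and it then equals $1/16$ of that energy. The chordal case answers a question of Ang, Park \& Wang. The Loewner--Kufarev energy of $\SLE_\infty$ and the Loewner energy of $\SLE_{0+}$ are both contractions of this rate function.

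Flow lines of a finite-energy field need not be unique. We show that in the plane, the foliation is nevertheless unique for all but countably many rotations of the vector field. This yields a single LDP for the flow lines of the free field from all points and in almost every direction.
\end{abstract}

\tableofcontents

\section{Introduction}

Schramm--Loewner evolutions ($\SLE_\kappa$) are conformally invariant random curves, driven by Brownian motion of speed $\kappa>0$. At both ends of the parameter range they concentrate on simple shapes, and the cost of deviating from these shapes is an energy of independent interest in complex analysis. As $\kappa\to0$ this is the \emph{Loewner energy}, whose loop version is finite exactly on Weil--Petersson quasicircles \cite{Wan19a,Wan19b,RW21}. As $\kappa\to\infty$ it is the \emph{Loewner--Kufarev energy} \cite{APW20,VW24}. See \cite{Wan22} for a survey.

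For small $\kappa$, large deviation principles (LDPs) are now available in strong topologies. Following work of Peltola \& Wang \cite{PW24} and Guskov \cite{Gus23}, Abuzaid \& Peltola \cite{AP25} treated full chordal and radial curves in the uniform metric. Force points and multiradial curves are treated in \cite{Kru24,AHP26,CHW26}.

Much less is known for large $\kappa$. Ang, Park \& Wang \cite{APW20} proved an LDP for radial $\SLE_\infty$ on a bounded time interval in the Carath\'eodory topology, using the Donsker--Varadhan theorem for the occupation measure of the driving process. In the chordal case these measures are not tight, and they posed the large deviations of chordal $\SLE_\infty$ as a question.

The two regimes are linked by duality \cite{Zha08,Dub09a}: for large $\kappa$, the boundary of an $\SLE_\kappa$ hull is a form of $\SLE_{16/\kappa}$. In the \emph{imaginary geometry} of Miller \& Sheffield \cite{MS16,MS17}, these boundaries are interpreted as flow lines of a vector field whose angle is a Gaussian free field (GFF). Guided by this picture, Viklund \& Wang \cite{VW20,VW24} found identities expressing both energies through the Dirichlet energy of tangent angles, and proved them by deterministic methods. To our knowledge, the LDP behind their identities has remained heuristic.

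In this article we establish that LDP.
\begin{itemize}[leftmargin=*]
\item We prove an LDP for chordal, radial, and whole-plane space-filling $\SLE_\infty$, in infinite time and jointly with the GFF (Theorem~\ref{thm:main}). Both energies above are obtained from its rate function by minimization (Corollary~\ref{cor:energies}).
\item We prove an LDP for the flow lines of the whole-plane GFF from all points and in almost every direction at once (Theorem~\ref{thm:angles}). It rests on a uniqueness theorem for the limiting equation (Theorem~\ref{thm:unique}).
\end{itemize}
There are two main difficulties. First, the limiting equation $\dot z=e^{i\varphi(z)}$ has an angle $\varphi$ that is only in $H^1$, and it can have many solutions. The curve is thus not determined by the field in the limit, although it is for each finite $\kappa$. Second, a space-filling curve has a continuum of hull boundaries, and all of them have to be controlled simultaneously, at all scales and up to the target point.

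\subsection{Prelude: Schilder's theorem for the free field}

\begin{df}
Random variables $X^\kappa$ in a metric space satisfy an LDP with \emph{good rate function} $I$ if the sets $\{I\le M\}$, $M<\infty$, are compact, and if for all open $G$ and closed $F$,
\[
\liminf_{\kappa\to\infty}\tfrac1\kappa\log\bP[X^\kappa\in G]\ge-\inf_G I,
\qquad
\limsup_{\kappa\to\infty}\tfrac1\kappa\log\bP[X^\kappa\in F]\le-\inf_F I .
\]
\end{df}

We treat three cases in parallel. The domain and target point $(\Dom,\tgt)$ are $(\bH,\infty)$ in the \emph{chordal case}, $(\bD,0)$ in the \emph{radial case}, and $(\bC,\infty)$ in the \emph{whole-plane case}. For open $U\subset\bC$, let $H^1_0(U)$ be the closure of $C_c^\infty(U)$ in the Sobolev space $H^1(\Chat)$ of the sphere. In particular, $H^1_0(\bC)=H^1(\Chat)$. We always take $\kappa>8$, and we write
\[
\cD(\varphi):=\frac1\pi\int_\bC|\nabla\varphi|^2,
\qquad
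\chi:=\frac{\sqrt\kappa}2-\frac2{\sqrt\kappa}.
\]

In the chordal and radial cases, let $h^\kappa$ be $\chi^{-1}$ times the zero-boundary GFF on $\Dom$, normalized so that the covariance of the GFF has the singularity $-\log|z-w|$. We view $h^\kappa$ in $\fH:=H^{-1}(\Chat)$. In the whole-plane case, let $h^\kappa$ be $\chi^{-1}$ times the mean-zero GFF on $\Chat$, plus an independent uniform constant in $[0,2\pi)$. In this case all fields are taken modulo $2\pi$, and $\fH:=H^{-1}(\Chat)/2\pi\bZ$. Since $\chi^2/\kappa\to1/4$, the LDP for Gaussian measures gives the following. (The uniform constant has rate zero.)

\begin{lemA}[{See \cite[Theorem~3.4.12]{DS89}}]\label{lem:schilder}
The fields $h^\kappa$ are exponentially tight in $\fH$. They satisfy an LDP whose good rate function equals $\cD(\varphi)/16$ for $\varphi\in H^1_0(\Dom)$, and $+\infty$ otherwise.
\end{lemA}

\subsection{Large deviations for space-filling SLE variants}

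Let $\eta$ be chordal $\SLE_\kappa$ from $0$ to $\infty$, radial $\SLE_\kappa$ from $1$ to $0$, or whole-plane space-filling $\SLE_\kappa$ from $\infty$ to $\infty$. It is coupled with $h^\kappa$ as in imaginary geometry (Section~\ref{sec:coupling}). Let $D_t$ be the part of $\Dom$ not visited up to time $t$. We forget the time parameterization and consider
\[
\Gamma^\kappa:=\{D_t : t \text{ is a finite time}\}\cup\{\Dom,\emptyset\}.
\]

Let $\fU$ consist of $\emptyset$, $\Dom$, and all simply connected domains $\Omega\subsetneq\Dom$ with locally connected boundary in $\Chat$; in the radial case we require $0\in\Omega$. The Riemann map parameterizes $\partial\Omega$ as an oriented loop in $\Chat$. For $\Omega=\emptyset$ or $\Omega=\bC$ we use the constant loop at $\tgt$. Let $d_0(\Omega,\Omega')$ be the Hausdorff distance between $\Chat\setminus\Omega$ and $\Chat\setminus\Omega'$, and set
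\[
d(\Omega,\Omega'):=d_0(\Omega,\Omega')+\inf_\sigma\,\sup_{s\in S^1}\dist_{\Chat}\big(\partial\Omega(s),\,\partial\Omega'(\sigma(s))\big),
\]
where $\sigma$ ranges over orientation-preserving homeomorphisms of $S^1$. Let $\fF$ be the space of non-empty compact subsets of $(\fU,d)$ with the Hausdorff metric $d_\fF$. So two families are close when each boundary in either one is uniformly close, as a curve, to a boundary in the other. We call $\Gamma\in\fF$ a \emph{complete chain} if it is connected, is totally ordered by inclusion, and contains $\Dom$ and $\emptyset$. The family $\Gamma^\kappa$ is one (Lemma~\ref{lem:continuity}).

\begin{df}\label{df:flow}
Let $\varphi\in H^1_0(\Dom)$, and let $\Omega\subset\Dom$ be a domain.
\begin{itemize}[leftmargin=*]
\item In the chordal and whole-plane cases, $\Omega$ is a \emph{flow domain} of $\varphi$ if there are a conformal map $f$ from $\bH$ onto $\Omega$ and a branch of $\omega_\Omega:=(\arg f')\circ f^{-1}$ such that $\varphi|_\Omega-\omega_\Omega\in H^1_0(\Omega)$.
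\item In the radial case, we take $f$ from $\bD$ onto $\Omega$ with $f(0)=0$ and set $\omega_\Omega(f(w)):=\arg\frac{wf'(w)}{f(w)}$. We require $\varphi|_\Omega-\omega_\Omega-\theta\in H^1_0(\Omega)$ for some constant $\theta=\theta(\Omega)\in\bR$.
\end{itemize}
A \emph{foliation} of $\varphi$ is a complete chain all of whose elements, other than $\emptyset$ and $\bC$, are flow domains of $\varphi$. Their boundaries are its \emph{leaves}. We write $\Fol(\varphi)$ for the set of foliations of $\varphi$.
\end{df}

The boundary values of the \emph{winding function} $\omega_\Omega$ give the tangent angle of $\partial\Omega$. Definition~\ref{df:flow} is therefore a weak way of saying that $\partial\Omega$ is an integral curve of $e^{i\varphi}$. In the radial case, it says that $\partial\Omega$ is a closed integral curve of the rotated field $ie^{i(\varphi-\theta)}z/|z|$, as in Duff's theory of limit cycles \cite{Duf53}. Leaves are Jordan curves (Lemma~\ref{lem:geometry}), and they may touch each other. The terminology is adapted from \cite{VW20,VW24}.

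\begin{thm}\label{thm:main}
In each of the chordal, radial, and whole-plane cases, the pairs $(h^\kappa,\Gamma^\kappa)$ satisfy an LDP on $\fH\times\fF$ as $\kappa\to\infty$, with good rate function
\[
I(\varphi,\Gamma):=
\begin{cases}
\frac1{16}\,\cD(\varphi), & \varphi\in H^1_0(\Dom)\text{ and }\Gamma\in\Fol(\varphi),\\
+\infty, & \text{otherwise}.
\end{cases}
\]
\end{thm}

\begin{cor}\label{cor:marginal}
The families $\Gamma^\kappa$ satisfy an LDP on $\fF$ with good rate function
\[
J(\Gamma):=\tfrac1{16}\inf\{\cD(\varphi) : \Gamma\in\Fol(\varphi)\}.
\]
In the chordal and whole-plane cases there is at most one such $\varphi$, and at almost every point $e^{i\varphi}$ is the unit tangent of the leaves.
\end{cor}

Thus the rate function of chordal $\SLE_\infty$ is $1/16$ of the Dirichlet energy of the tangent angle of the foliation. It vanishes only for the foliation by horizontal lines.

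We next recover the two known energies. A radial complete chain, parameterized so that the conformal radius is $e^{-t}$, solves the Loewner--Kufarev equation with driving probability measures $(\rho_t)_{t\ge0}$ on the circle. A Jordan curve $\gamma$ through $\infty$ has two sides, uniformized by maps $f,f_*$ from $\bH$ fixing $\infty$. Their Loewner--Kufarev energy and loop Loewner energy are
\[
S(\rho)=\frac12\int_0^\infty\!\!\int_0^{2\pi}\big|\partial_x\sqrt{\rho_t(x)}\big|^2\,dx\,dt,
\qquad
I^L(\gamma)=\frac1\pi\int_\bH\big(|\nabla\arg f'|^2+|\nabla\arg f_*'|^2\big).
\]
Here $S(\rho)=\infty$ unless $\rho_t$ has a density with absolutely continuous square root for almost every $t$. This expression for $I^L$ is due to Wang \cite{Wan19b}.

\begin{cor}\label{cor:energies}
\begin{enumerate}[(i)]
\item In the radial case, $J(\Gamma)=S(\rho)$ for every complete chain $\Gamma$.
\item In the whole-plane case, for every Jordan domain $\Omega$ with $\infty\in\partial\Omega$,
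\[
\inf\{J(\Gamma) : \Omega\in\Gamma\}=\tfrac1{16}\,I^L(\partial\Omega).
\]
\end{enumerate}
\end{cor}

By item (i), Corollary~\ref{cor:marginal} extends the LDP of \cite{APW20} to infinite time and to the metric of curves. Item (i) is also a variational form of the energy duality of \cite{VW24}, and item (ii) is a form of the flow-line identity of \cite{VW20}. Here they follow from the LDP. The factor $16$ is the one in SLE duality: the cost $\exp(-\kappa I^L/16)$ of a single leaf equals $\exp(-I^L/\kappa^*)$ for $\kappa^*=16/\kappa$.

We now outline the proof of Theorem~\ref{thm:main}, which makes no use of occupation measures. As in \cite{AP25}, we first work in a weak topology and then strengthen it on exponentially likely events.
\begin{enumerate}[1.]
\item The metric $d_0$ gives a compact space, so LDPs hold along subsequences. It remains to identify their rate functions.
\item The Markov property of the coupling shows that, up to events of arbitrarily high cost, every component of a limit of the domains $D_t$ is a flow domain. A blow-up analysis shows that there is at most one component. This gives the upper bound.
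\item For the lower bound we \emph{open up} finitely many leaves by inserting thin conformal strips. This changes $\varphi$ very little in $H^1$, but it forces every foliation of the new field to be close to the prescribed one. The lower bound then follows from Lemma~\ref{lem:schilder}.
\item A Gaussian estimate over connected sets of Whitney squares shows that no $D_t$ has long thin fjords. This upgrades $d_0$ to $d$. It takes the place of both the exponential tightness and the escape estimates of \cite{AP25}.
\end{enumerate}
The chordal and radial couplings are constructed below from the Loewner equation. The whole-plane case also uses the construction of the curve in \cite{MS17,DMS21}, quoted as Lemma~\ref{lem:IG}.

\subsection{Large deviations for flow lines of all angles}

Consider the whole-plane case. The curve $\eta$ is a measurable function of $h^\kappa$. For each $\theta\in\bR/2\pi\bZ$, the field $h^\kappa+\theta$ has the same law as $h^\kappa$, so it defines a chain $\Gamma^\kappa_\theta$. The boundary in $\Gamma^\kappa_\theta$ through a fixed point consists of two opposite GFF flow lines from that point. These are $\SLE_{16/\kappa}$-type curves, whose angle rotates with $\theta$. So the family $(\Gamma^\kappa_\theta)_\theta$ records the whole imaginary geometry of the field.

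For a fixed angle, the limiting foliation need not be unique (Remark~\ref{rem:example}). However, such angles are rare.

\begin{thm}\label{thm:unique}
In the whole-plane case, let $\varphi\in H^1(\Chat)$. For all but countably many $\theta$, the set $\Fol(\varphi+\theta)$ has exactly one element, denoted by $\Gamma[\varphi+\theta]$.
\end{thm}

Note that $\varphi$ may be discontinuous and unbounded, and that the divergence of $e^{i\varphi}$ is only square integrable. Let $L^0(\fF)$ be the space of measurable maps from $\bR/2\pi\bZ$ to $\fF$, modulo null sets, with the metric $\int d_\fF(\Gamma_\theta,\Gamma'_\theta)\,d\theta$.

\begin{thm}\label{thm:angles}
The pairs $(h^\kappa,(\Gamma^\kappa_\theta)_\theta)$ satisfy an LDP on $\fH\times L^0(\fF)$. The good rate function equals $\cD(\varphi)/16$ if $\varphi\in H^1(\Chat)$ and $\Gamma_\theta=\Gamma[\varphi+\theta]$ for almost every $\theta$, and $+\infty$ otherwise.
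\end{thm}

\section{Preliminaries}

The letters $c,c_1,c_2,\dots$ denote positive universal constants; $c$ may change from line to line. \emph{Non-radial} means chordal or whole-plane.

\subsection{Topological spaces}

\begin{itemize}[leftmargin=*]
\item \textbf{The weak topology.} The open subsets of $\Dom$ form a compact metric space under $d_0$. Its non-empty compact subsets form a compact metric space $\fF_0$, and the inclusion $\fF\subset\fF_0$ is continuous. If $D_m\to U$ in $d_0$ and $z_0\in U$, then $D_m$ converges in the Carath\'eodory kernel sense at $z_0$ to the component of $U$ containing $z_0$ (see \cite[Section~1.4]{Pom92}).

\item \textbf{Sobolev spaces.} Let $U\ne\bC$ be simply connected, with Green's function $G_U$. Then $\cD^{1/2}$ is an equivalent norm on $H^1_0(U)$, so this space is conformally invariant. For $\xi\in C_c^\infty(U)$, the quantity
\[
q_U(\xi):=\iint G_U(z,w)\,\xi(z)\,\xi(w)\,d^2z\,d^2w
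\]
is a constant multiple of the squared dual norm of $\xi$.

\item \textbf{Harmonic functions.} Let $u$ be harmonic in such a domain. Let $\sigma$ be a hyperbolic geodesic segment of length $\ell$, and let $N(\sigma)$ be its hyperbolic $1$-neighborhood. Then
\begin{equation}\label{eq:geodesic}
\int_\sigma|\nabla u|\,|dz|\le c\,(1+\ell)^{1/2}\Big(\int_{N(\sigma)}|\nabla u|^2\Big)^{1/2}.
\end{equation}
For $\ell\le1$ this follows from subharmonicity of $|\nabla u|^2$ and conformal invariance. In general, cut $\sigma$ into unit pieces and apply the Cauchy--Schwarz inequality.
\end{itemize}

For $z\in\Dom\setminus\{\tgt\}$, the conditions $z\in\Omega$ and $z\notin\overline\Omega$ are both open in $(\fU,d)$. For the second, suppose that $z\notin\overline\Omega$ and $\Omega_n\to\Omega$. A small disk about $z$ eventually misses $\partial\Omega_n$ and meets $\Chat\setminus\Omega_n$, so it misses $\overline{\Omega_n}$.

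\begin{lem}\label{lem:chains}
Let $\Gamma$ be a complete chain.
\begin{enumerate}[(i)]
\item Every $z\in\Dom\setminus\{\tgt\}$ lies on $\partial\Omega$ for some $\Omega\in\Gamma$.
\item An open subset of $\Dom$ that is comparable by inclusion with every element of $\Gamma$ belongs to $\Gamma$.
\item For each $\eps>0$, there are $\Dom=\Omega_0\supset\dots\supset\Omega_{n+1}=\emptyset$ in $\Gamma$ with $d_0(\Omega_j,\Omega_{j+1})<\eps$ for all $j$.
\end{enumerate}
\end{lem}

\begin{proof}
If (i) failed, the two open conditions above would disconnect $\Gamma$. For (ii), the elements containing the given set and those contained in it form two non-empty closed sets covering $\Gamma$, so they intersect. For (iii), connectedness gives a finite sequence from $\Dom$ to $\emptyset$ with steps smaller than $\eps$. Sort it by inclusion. Any two neighbors in the sorted list lie between the two ends of some step, so they are at $d_0$-distance less than $\eps$.
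\end{proof}

\subsection{Loewner flows and the coupling with the free field}\label{sec:coupling}

\textbf{Chordal and radial cases.} Let $W=\sqrt\kappa B$, and let $g_t$ solve
\[
\partial_tg_t=\frac2{g_t-W_t}
\qquad\text{or}\qquad
\partial_tg_t=g_t\,\frac{e^{iW_t}+g_t}{e^{iW_t}-g_t},
\]
respectively. We use the following standard facts for $\kappa>8$ \cite{RS05,MS17}. The flow is generated by a continuous curve $\eta$, which fills $\overline\Dom$ and tends to $\tgt$. The domain of $g_t$ is exactly $D_t=\Dom\setminus\eta[0,t]$, and $\overline{D_t}=\eta[t,\infty]$. We write $f_t:=g_t^{-1}$, $\omega_t:=\omega_{D_t}$, and $\delta_t(z):=\dist(z,\partial D_t)$.

We recall the coupling of \cite{Dub09b,MS16}, using Hadamard's formula as in \cite{IK13}. On $D_t$, set
\[
Z_t:=g_t-W_t,\quad P_t:=-2\Im\frac1{Z_t},
\qquad\text{respectively}\qquad
Z_t:=e^{-iW_t}g_t,\quad P_t:=\Re\frac{1+Z_t}{1-Z_t}.
\]
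Extend $P_t$ and $G_{D_t}$ by zero outside $D_t$. The Loewner equation gives $\partial_tG_{D_t}(z,w)=-P_t(z)P_t(w)$ for distinct $z,w\in D_t$. A point leaves $D_t$ only when $\eta$ reaches it, and then $G_{D_t}(z,w)$ tends to zero by the Beurling estimate. Hence, for every $\xi\in C_c^\infty(\Dom)$,
\begin{equation}\label{eq:hadamard}
q_t(\xi):=q_{D_t}(\xi)=\int_t^\infty(P_s,\xi)^2\,ds .
\end{equation}
We define
\begin{equation}\label{eq:field}
(h^\kappa,\xi):=\frac1\chi\int_0^\infty(P_s,\xi)\,dB_s .
\end{equation}
This integral has the deterministic total quadratic variation $q_0(\xi)/\chi^2$. It is therefore a centered Gaussian with that variance, and $\chi h^\kappa$ is a zero-boundary GFF.

On $D_t$, let $u_t:=\chi^{-1}\int_0^tP_s\,dB_s$. It\^o's formula for $\log Z_t$, respectively $\log(1-Z_t)$, gives
\begin{align}
u_t(z)&=\omega_t(z)+\frac{4\,(\arg Z_t(z)-\arg z)}{\kappa-4},\label{eq:ito-chordal}\\
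u_t(z)&=\omega_t(z)+\frac1{\kappa-4}\Big(2W_t+4\arg\frac{1-Z_t(z)}{1-z}-2\arg\frac{g_t(z)}z\Big),\label{eq:ito-radial}
\end{align}
where all branches are continued in time from $t=0$. In the chordal case, $\chi h^\kappa+\frac2{\sqrt\kappa}(\arg z-\frac\pi2)$ is a GFF with boundary values $\pm\pi/\sqrt\kappa$, and $\eta$ is its counterflow line in the sense of \cite{MS16}.

\medskip\noindent
\textbf{Whole-plane case.} We quote the following from \cite[Theorems~1.1, 1.2, 1.11, 1.16 and Section~4.3]{MS17} and \cite[Section~1.4.1]{DMS21}; see also \cite[Section~1.2.2]{GHMS17}. Our field is the one used there divided by $\chi$. Conventions for angles differ by a deterministic additive constant, which does not change the law of the field.

\begin{lemA}\label{lem:IG}
Whole-plane space-filling $\SLE_\kappa$ is a continuous curve $\eta\colon[-\infty,\infty]\to\Chat$ with $\eta(\pm\infty)=\infty$. Modulo reparameterization it is a measurable function of $h^\kappa$, and its time reversal is the curve associated with $h^\kappa+\pi$.

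A fixed point $z\in\bC$ is almost surely visited at a single time $\tau_z$, and $D_{\tau_z}=\bC\setminus\eta(-\infty,\tau_z]$ is a Jordan domain. Let $F\colon\bH\to D_{\tau_z}$ be conformal with $F(0)=z$ and $F(\infty)=\infty$. Conditionally on $D_{\tau_z}$, the pair
\[
F^{-1}\circ\eta|_{[\tau_z,\infty)},
\qquad
h^\kappa\circ F-\arg F'-\frac{4\,(\arg(\cdot)-\pi/2)}{\kappa-4}
\]
has the law of the chordal curve and field above, the field being taken modulo $2\pi$.
\end{lemA}

For $t\ge\tau_z$, we let $f_t$ be the composition of $F$ with the corresponding chordal map, and we define $\omega_t$, $\delta_t$, $q_t$ as before. A \emph{starting time} means $\tau=0$ in the chordal and radial cases, and $\tau=\tau_z$ for a fixed $z$ in the whole-plane case. Let $\mathcal G_t$ be the filtration generated by $D_\tau$ and $\eta|_{[\tau,t]}$.

\begin{lem}\label{lem:coupling}
For each starting time $\tau$, there are harmonic functions $u_t$ on $D_t$, $t\ge\tau$, jointly continuous in time and space and with $\mathcal G_t$-measurable gradients, such that the following hold.
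\begin{enumerate}[(i)]
\item We have $|\nabla u_t-\nabla\omega_t|\le c/(\kappa\,\delta_t)$. In the non-radial cases, also $|u_t-\omega_t|\le c/\kappa$ for a suitable branch of $\omega_t$.
\item For each $\xi\in C_c^\infty(\Dom)$, there is a standard Brownian motion $\beta$ such that $(h^\kappa-u_t,\xi)=\chi^{-1}\beta(q_t(\xi))$ for all $t\ge\tau$ with $\supp\xi\subset D_t$.
\item Let $T\ge\tau$ be a stopping time. Given $\mathcal G_T$, on the event $T<\infty$, the field $\chi(h^\kappa-u_T)$ on $D_T$ is a zero-boundary GFF.
\end{enumerate}
\end{lem}

\begin{proof}
\textbf{Chordal and radial cases.} Apart from $W_t$ and $\arg(g_t(z)/z)$, the correction terms in \eqref{eq:ito-chordal} and \eqref{eq:ito-radial} are harmonic functions bounded by $c/\kappa$. By the Koebe distortion theorem, the gradient of $\arg(g_t(z)/z)$ is at most $c/\delta_t$. This gives (i).

When $\supp\xi\subset D_t$, the stochastic Fubini theorem gives $(h^\kappa-u_t,\xi)=\chi^{-1}\int_t^\infty(P_s,\xi)\,dB_s$. By \eqref{eq:hadamard}, the integral in \eqref{eq:field} stopped at time $t$ is $\chi^{-1}\tilde\beta(q_0(\xi)-q_t(\xi))$ for a Brownian motion $\tilde\beta$. Reversing $\tilde\beta$ from the deterministic time $q_0(\xi)$ gives (ii). The quadratic variation remaining after $T$ is the $\mathcal G_T$-measurable quantity $q_T(\xi)/\chi^2$, which gives (iii).

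\textbf{Whole-plane case.} Add $\arg F'+4(\arg(\cdot)-\pi/2)/(\kappa-4)$ to the chordal function $u_t$, and transport the sum by $F$. Choose the multiple of $2\pi$ to match the representative of $h^\kappa$. The claims then follow from Lemma~\ref{lem:IG}.
\end{proof}

\begin{lem}\label{lem:continuity}
Almost surely, $\Gamma^\kappa$ is a complete chain.
\end{lem}

\begin{proof}
It suffices to show that $t\mapsto D_t$ is $d$-continuous on the closed time interval. Continuity in $d_0$ follows from continuity of $\eta$. So does continuity at infinite times, where the boundaries shrink to $\tgt$.

The complement of $D_t$ is locally connected, so each $f_t$ extends continuously to the boundary. For nearby finite times $s<t$, we have $f_t=f_s\circ\Phi$, where $\Phi$ is uniformly close to the identity and maps onto the complement of a small hull at the driving point. Moreover, $f_s$ maps that hull into $\eta[s,t]$. By uniform continuity of whichever of $f_s,f_t$ is held fixed, their uniform spherical distance tends to zero as $t-s\to0$. This also covers the whole-plane case. Indeed, every past $\eta(-\infty,t]$ has non-empty interior, so every finite time exceeds $\tau_z$ for some rational $z$.
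\end{proof}

\section{Flow lines of finite-energy fields}

This section is deterministic. Let $\Omega$ be a flow domain of $\varphi$, with conformal map $f$.

In the radial case we use the logarithmic coordinate $z=e^{i\zeta}$. The map $f$ lifts to a univalent map of $\bH$ that commutes with translation by $2\pi$. The derivative of the lift at $w$ is $e^{iw}f'(e^{iw})/f(e^{iw})$. We denote the lift again by $f$, and we write $\varphi$ for $\zeta\mapsto\varphi(e^{i\zeta})-\theta(\Omega)$.

In all cases, put $\psi:=\varphi\circ f-\arg f'$. Conformal invariance and Hardy's inequality give
\begin{equation}\label{eq:hardy}
\int_V\Big(|\nabla\arg f'|^2+\frac{\psi^2}{(\Im w)^2}\Big)<\infty
\end{equation}
for every bounded $V\subset\bH$. In the non-radial cases this also holds for $V=\bH$.

\subsection{Blow-ups of flow domains}

Let $\varphi_p(r)$ be the mean of $\varphi$ over the annulus $\{r/4<|z-p|<2r\}$.

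\begin{lem}\label{lem:blowup}
The map $f$ extends continuously to $\bH\cup\bR$. Let $a\in\bR$, $p=f(a)$, and $r=r(y):=y|f'(a+iy)|$. As $y\to0$, we have $r\to0$ and
\begin{equation}\label{eq:blowup}
f(a+y\zeta)=p+r\,e^{i\varphi_p(r)}\big(\zeta+o(1)\big),
\end{equation}
uniformly for $\zeta$ in bounded subsets of $\bH\cup\bR$. In the non-radial cases, as $y\to\infty$ we have $r\to\infty$, and \eqref{eq:blowup} holds with $a=0$ and with $p$ replaced by $0$.
\end{lem}

\begin{proof}
Let $\ell(w,w')$ be the hyperbolic distance. By \eqref{eq:geodesic} and \eqref{eq:hardy},
\begin{equation}\label{eq:growth}
|\log f'(w)-\log f'(w')|\le C\,(1+\ell(w,w'))^{1/2}.
\end{equation}
This holds on bounded sets, and on all of $\bH$ in the non-radial cases. It gives the limits of $r$. It also gives $|f'(w)|\le C(\Im w)^{-1/2}$ on bounded sets, and hence the continuous extension.

In either limit, consider
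\[
F_y(\zeta):=\frac{f(a+y\zeta)-f(a)}{y\,f'(a+iy)} .
\]
For compact $K\subset\bH$, the integral in \eqref{eq:hardy} over $a+yK$ tends to zero. Hence $F_y'\to1$ locally uniformly in $\bH$. By \eqref{eq:growth}, we have $|F_y'(\zeta)|\le C(\Im\zeta)^{-1/2}$ on bounded sets, uniformly in $y$. Since $F_y(0)=0$, it follows that $F_y(\zeta)\to\zeta$ uniformly on bounded subsets of $\bH\cup\bR$. When $y\to\infty$, we may replace $f(0)$ by $0$, because $r\to\infty$.

It remains to show that $\arg f'(a+iy)-\varphi_p(r)\to0$. Average the identity $\arg f'=\varphi\circ f-\psi$ over the disk $B(a+iy,y/2)$. The left side gives $\arg f'(a+iy)$, and the mean of $\psi$ tends to zero by \eqref{eq:hardy}. The mean of $\varphi\circ f$ is the integral of $\varphi$ against a probability density that is bounded by $c/r^2$ and supported in the annulus. By the Poincar\'e inequality, it differs from $\varphi_p(r)$ by at most $c$ times the $L^2$-norm of $\nabla\varphi$ on the annulus. This norm tends to zero.
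\end{proof}

Taking $\zeta=\pm1$ in \eqref{eq:blowup}, we obtain the following fact.
\begin{equation}\label{eq:tangent}
\text{If $\varphi_p(r)\to\alpha$ as $r\to0$, then $\partial\Omega$ has the oriented tangent $e^{i\alpha}$ at $p$.}
\end{equation}

\begin{lem}\label{lem:geometry}
\begin{enumerate}[(i)]
\item Every flow domain is a Jordan domain in $\Chat$, and $f(\infty)=\infty$ in the non-radial cases. Any two flow domains of $\varphi$ intersect.
\item Suppose that $\varphi$ is smooth near $\partial\Omega\setminus\{\infty\}$. Then this curve is an integral curve of $e^{i\varphi}$, and it meets the boundary of no other flow domain of $\varphi$.
\item In the whole-plane case, let $\Omega'$ be a flow domain of $\varphi+\theta$, where $\theta\notin\pi\bZ$. Then $\partial\Omega\cap\partial\Omega'$ contains at most one finite point.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By \eqref{eq:blowup} and Rouch\'e's theorem, the point $p+ire^{i\varphi_p(r)}$ has a preimage in $B(a+iy,y/2)$ when $y$ is small. By continuity, $r(y)$ takes all small positive values as $y\to0$. If $f(a)=f(b)=p$ with $a\ne b$, this point would therefore have preimages near both $a$ and $b$, contradicting univalence. So $f$ is injective on $\bR$. In the radial case, periodicity then shows that the original map is injective on the circle. Any two radial flow domains contain $0$.

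In the non-radial cases, \eqref{eq:blowup} for $y\to\infty$ shows that $f(w)\to\infty$ as $w\to\infty$ in $\bH\cup\bR$. It also shows that every flow domain contains $ire^{i\varphi_0(r)}$ for all large $r$.

(ii) By \eqref{eq:tangent}, wherever $\varphi$ is smooth, the boundary of a flow domain has a continuously varying oriented tangent. It is thus a $C^1$ curve there. So $\partial\Omega\setminus\{\infty\}$ is an integral curve of $e^{i\varphi}$. Near it, the boundary of another flow domain $\Omega'$ is an integral curve of $e^{i(\varphi+\alpha)}$. Here $\alpha=\theta(\Omega)-\theta(\Omega')$ in the radial case, and $\alpha=0$ otherwise.

Suppose that the two boundaries share a finite point. If $\alpha\in\pi\bZ$, they coincide by uniqueness for smooth differential equations. Then $\Omega=\Omega'$, since these Jordan domains intersect. Otherwise we are in the radial case, and the closed curve $\partial\Omega'$ crosses $\partial\Omega$ transversally at each common point, always in the same direction. This is impossible.

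(iii) After exchanging the two domains if necessary, we may assume that $\sin\theta>0$. Let $f_1$ be the conformal map of $\Omega'$, and let $p=f(a)=f_1(a_1)$ be a finite common boundary point. For $z\ne p$, put
\[
v(z):=e^{-i\varphi_p(|z-p|)}\,\frac{z-p}{|z-p|}.
\]
By the Poincar\'e inequality, $\varphi_p(r')-\varphi_p(r)\to0$ when $r\to0$ and $r'/r\to1$. So \eqref{eq:blowup} gives $v(f(a+y\zeta))\to\zeta$, uniformly on the closed upper unit semicircle. Since $f$ is a homeomorphism of the closures, $\liminf\Im v(z)\ge0$ as $z\to p$ in $\overline\Omega$. Conversely, by Rouch\'e's theorem, every $z$ close to $p$ with $\Im v(z)\ge\frac12\sin\theta$ lies in $\Omega$.

Applied to $\Omega'$, formula \eqref{eq:blowup} gives $v(f_1(a_1\pm y))\to\pm e^{i\theta}$. Hence $f_1(a_1+y)\in\Omega$ and $f_1(a_1-y)\notin\overline\Omega$ for small $y>0$. After a common point, the curve $\partial\Omega'$ thus stays in $\Omega$ until the next one. But a next finite common point would have to be approached from outside $\overline\Omega$, so there is none.
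\end{proof}

\subsection{Opening up a foliation}

The next lemma is the key to the lower bound. We push part of the field away from a leaf and fill the gap with equipotentials, which are the leaves of least energy in \cite{VW24}.

\begin{lem}\label{lem:opening}
Let $\Omega_1\supset\dots\supset\Omega_n$ be flow domains of $\varphi\in H^1_0(\Dom)$, and let $\eps>0$. There are $\varphi'\in H^1_0(\Dom)$ with $\|\varphi'-\varphi\|_{H^1}<\eps$ and flow domains $\Omega_1'\supset\dots\supset\Omega_n'$ of $\varphi'$ with $d_0(\Omega_j,\Omega_j')<\eps$, such that every foliation of $\varphi'$ contains all of the $\Omega_j'$.
\end{lem}

\begin{proof}
Let $f$ and $\psi$ be associated with $\Omega_1$, and extend $\psi$ by zero to the lower half-plane. For $s>0$, define
\[
T_s:=f\circ(\,\cdot+is)\circ f^{-1},
\qquad
\varphi^s:=\varphi+\big(\psi(\,\cdot-is)-\psi\big)\circ f^{-1}.
\]
In the radial case these objects descend to the disk, where the shift becomes a dilation. The added term lies in $H^1_0(\Omega_1)$, and it tends to zero in that space as $s\to0$. We note three properties.
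\begin{itemize}[leftmargin=*]
\item We have $\varphi^s\circ f=\arg f'+\psi(\,\cdot-is)$. Therefore $\Omega_1':=f(\bH+is/2)$ is a flow domain of $\varphi^s$. Moreover, $\varphi^s$ is harmonic on the \emph{collar} $f(\{0<\Im w<s\})$, which contains $\partial\Omega_1'\setminus\{\infty\}$.
\item We have $\varphi^s\circ T_s=\varphi+\arg T_s'$ on $\Omega_1$. If $f_j$ is the conformal map of $\Omega_j$, this gives
\[
\varphi^s\circ(T_s\circ f_j)-\arg(T_s\circ f_j)'=\varphi\circ f_j-\arg f_j'.
\]
So each $T_s(\Omega_j)$ is a flow domain of $\varphi^s$. It lies in $\Omega_1'$ and is disjoint from the collar.
\item By Lemma~\ref{lem:geometry}(i), the maps $T_s$ tend to the identity uniformly on $\overline{\Omega_1}$ in the spherical metric. Hence $T_s(\Omega_j)\to\Omega_j$ and $\Omega_1'\to\Omega_1$ in $d_0$.
\end{itemize}
Fix a small $s$, and repeat the construction for $\varphi^s$ and $T_s(\Omega_2)\supset\dots\supset T_s(\Omega_n)$. All later steps change the field by elements of $H^1_0(T_s(\Omega_2))\subset H^1_0(\Omega_1')$. They therefore preserve the collar and keep $\Omega_1'$ a flow domain.

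After $n$ steps we obtain $\varphi'$ and domains $\Omega_j'$ such that $\varphi'$ is smooth near each $\partial\Omega_j'\setminus\{\infty\}$. By Lemma~\ref{lem:chains}(i), any foliation of $\varphi'$ has a leaf through a given finite point of $\partial\Omega_j'$. By Lemma~\ref{lem:geometry}(ii), the corresponding domain is $\Omega_j'$.
\end{proof}

\begin{cor}\label{cor:opening}
Let $\Gamma\in\Fol(\varphi)$ and $\eps>0$. There is $\varphi'\in H^1_0(\Dom)$ with $\|\varphi'-\varphi\|_{H^1}<\eps$ such that every foliation of $\varphi'$ is within distance $4\eps$ of $\Gamma$ in $\fF_0$.
\end{cor}

\begin{proof}
Take distinct $\Omega_0,\dots,\Omega_{n+1}$ as in Lemma~\ref{lem:chains}(iii), and apply Lemma~\ref{lem:opening} to $\Omega_1,\dots,\Omega_n$. Set $\Omega_0':=\Dom$ and $\Omega_{n+1}':=\emptyset$. Every element of $\Gamma$ is within $\eps$ of some $\Omega_j$. Every element of a foliation of $\varphi'$ lies between two consecutive $\Omega_j'$, so it is within $3\eps$ of both.
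\end{proof}

\begin{remark}\label{rem:example}
Foliations need not be unique. Let $b_1,b_2\le1/2$ be squares of smooth bump functions on disjoint intervals, and let $b=b_1+b_2$. Consider first the graphs of $s_1b_1+s_2b_2$, with $(s_1,s_2)$ on an increasing path from $(0,0)$ to $(1,1)$. Continue with the graphs of $s+(1-s)b$ for $s\in[0,1]$, and use horizontal lines elsewhere. The tangent angle $\varphi$ is continuous, and it has finite energy because $\int b'^2/b<\infty$. It does not depend on the path, whereas the foliation does. Theorem~\ref{thm:main} says that all orders of filling the two bumps have the same cost.
\end{remark}

\section{Large deviations of SLEs: infinite time}

\subsection{Exponentially likely events and their limits}

Through each $z\in D_t\setminus\{\tgt\}$ passes a hyperbolic geodesic to $\tgt$. It is the image under $f_t$ of a vertical line, or of a radius in the radial case. The part from $z$ to $\tgt$ is the \emph{inward ray}, and the part from $z$ to the boundary in the other direction is the \emph{outward ray}. Set $K_k:=\{|z|\le k\}$ in the non-radial cases, and $K_k:=\{1/k\le|z|\le1\}$ in the radial case. The following estimate is proved in Section~\ref{sec:fjord}.

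\begin{prop}[Fjord estimate]\label{prop:fjord}
For all $M<\infty$ and $k\in\mathbb N$, there is $C=C(M,k)$ with the following property. For each starting time $\tau$, outside an event of probability at most $e^{-(M+o(1))\kappa}$, for all $t\ge\tau$ and all $z\in K_k\cap D_t$ with $\delta_t(z)\le1$,
\begin{equation}\label{eq:fjord}
\text{the outward ray from $z$ has Euclidean length at most } C\,\delta_t(z)^{1/2}.
\end{equation}
\end{prop}

Suppose that \eqref{eq:fjord} holds on $K_{2k}$. From $z\in K_k\cap D_t$, follow the inward ray to a point $z'$ with $|z'-z|=1/(2k)$. The outward ray from $z'$ passes through $z$, so it has length at least $1/(2k)$. Hence there is $r_k=r_k(M)>0$ such that
\begin{equation}\label{eq:inward}
\text{the inward ray from any $z\in K_k\cap D_t$ contains a point $z'\in K_{2k}$ with $\delta_t(z')\ge r_k$.}
\end{equation}

Fix $M<\infty$, and enumerate the rational points as $z_1=0,z_2,\dots$. Fix also $\xi_1,\xi_2,\ldots\in C_c^\infty(\Dom)$ such that every test function is a uniform limit of functions $\xi_j$ supported arbitrarily close to its support. Let $E_m^\kappa$ be the event that the following hold for $\tau=0$, or for $\tau=\tau_{z_1},\dots,\tau_{z_m}$ in the whole-plane case.
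\begin{enumerate}[(E1)]
\item For all $j\le m$ and $t\ge\tau$ with $\supp\xi_j\subset D_t$ and $q_t(\xi_j)\le m$,
\[
|(h^\kappa-u_t,\xi_j)|\le\big(8M\,q_t(\xi_j)\big)^{1/2}+1/m .
\]
\item The bound \eqref{eq:fjord} holds for all $k\le m$. In the whole-plane case, it holds for the time reversal of $\eta$ as well.
\end{enumerate}
These events decrease in $m$. By Schilder's theorem, $\chi^{-1}\beta$ satisfies an LDP in $C[0,m]$ with rate function $\frac18\int\dot w^2$. A path with $|w(q)|\ge(8Mq)^{1/2}+1/m$ for some $q$ has rate at least $M$. So Lemma~\ref{lem:coupling}(ii) and Proposition~\ref{prop:fjord} give
\begin{equation}\label{eq:likely}
\limsup_{\kappa\to\infty}\tfrac1\kappa\log\bP\big[(E_m^\kappa)^c\big]\le-M\qquad\text{for every } m.
\end{equation}
We remove from $E_m^\kappa$ the null set on which the almost sure statements of Section~\ref{sec:coupling} fail.

\begin{prop}\label{prop:limits}
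Let $\kappa_m\to\infty$, and let $(h_m,\Gamma_m)$ be the value of $(h^{\kappa_m},\Gamma^{\kappa_m})$ at some outcome in $E_m^{\kappa_m}$. Suppose that $(h_m,\Gamma_m)\to(\varphi,\Gamma)$ in $\fH\times\fF_0$, with $\varphi\in H^1_0(\Dom)$. Then $\Gamma\in\Fol(\varphi)$, and $\Gamma_m\to\Gamma$ in $\fF$.
\end{prop}

\begin{proof}
We prove the following claim: \emph{if $D_m\in\Gamma_m$ and $D_m\to U$ in $d_0$, then $U$ is $\emptyset$, $\bC$, or a flow domain of $\varphi$, and $D_m\to U$ in $d$.}

The hypotheses pass to subsequences, so we may extract subsequences freely. We may assume that $D_m=D_{t_m}$ for finite times $t_m$. We abbreviate $f_m,\omega_m,u_m,\delta_m$ accordingly. In the whole-plane case, we choose representatives such that $h_m\to\varphi$ in $H^{-1}(\Chat)$.

\textbf{Step 1: A common starting time.} This step concerns only the whole-plane case. If $U=\bC$, the loops $\partial D_m$ shrink to $\infty$ and the claim holds. Otherwise, we show that $t_m\ge\tau_z$ along a subsequence, for a fixed rational $z$. Suppose that $t_m<\tau_0$ for all large $m$. The past $\eta[-\infty,t_m]$ meets a fixed bounded set, and it is the closure of the unvisited domain of the reversed curve. By \eqref{eq:inward} for the reversed curve, that domain contains a disk of fixed radius with bounded center. Along a subsequence it contains a fixed rational point $z$, and then $\tau_z<t_m$. So in all cases we may assume that (E1) and (E2) apply at the times $t_m$.

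\textbf{Step 2: The field on a component.} Let $\Omega$ be a component of $U$, and fix $z_0\in\Omega$. The set $\Chat\setminus U$ is a non-degenerate continuum, so $\Omega$ is simply connected and differs from $\bC$. We use the kernel theorem as follows.
\begin{enumerate}[(a)]
\item In the non-radial cases, precompose $f_m$ with an affine automorphism of $\bH$ so that $f_m(i)=z_0$. This changes neither $\omega_m$ nor the rays. A subsequence converges to a conformal map $f\colon\bH\to\Omega$.
\item In the radial case with $0\in\Omega$, the maps $f_m$ converge to the Riemann map $f\colon\bD\to\Omega$.
\item In the radial case with $0\notin\Omega$, use logarithmic coordinates and normalize the lifted maps as in (a), at a lift of $z_0$. A subsequence converges to a conformal map $f\colon\bH\to\tilde\Omega$, where $\zeta\mapsto e^{i\zeta}$ maps $\tilde\Omega$ bijectively onto $\Omega$.
\end{enumerate}
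In each case $\nabla\omega_m$ converges locally uniformly on $\Omega$. By Lemma~\ref{lem:coupling}(i), $\nabla u_m$ has the same limit. Also, $q_{D_m}(\xi)\to q_\Omega(\xi)$ for $\xi\in C_c^\infty(\Omega)$. Apply (E1) to one function $\xi_j$ supported in $\Omega$ with non-zero integral. This bounds $(u_m,\xi_j)$, so a subsequence of $u_m$ converges locally uniformly to a harmonic function $u$ on $\Omega$. Passing to the limit in (E1) for all $j$, and then using density, we get
\[
|(\varphi-u,\xi)|\le\big(8M\,q_\Omega(\xi)\big)^{1/2},\qquad\xi\in C_c^\infty(\Omega).
\]
By the Riesz representation theorem, $\varphi|_\Omega-u\in H^1_0(\Omega)$.

\textbf{Step 3: There is at most one component.} In case (a), Lemma~\ref{lem:coupling}(i) shows that $u$ is a branch of $(\arg f')\circ f^{-1}$. In case (b), $u-\omega_\Omega$ is constant. In both cases, $\Omega$ is a flow domain of $\varphi$.

In case (c), $\arg f'$ differs by a constant from $u\circ e^{if}$, so it has finite Dirichlet energy on all of $\bH$. Then \eqref{eq:growth} holds on $\bH$, and $y|f'(iy)|\to\infty$ as $y\to\infty$. By the Koebe $1/4$-theorem, $\tilde\Omega$ contains arbitrarily large disks. This contradicts the injectivity of $e^{i\zeta}$ on $\tilde\Omega$, so case (c) does not occur.

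Any two flow domains intersect by Lemma~\ref{lem:geometry}(i). Hence $U$ is empty or is a single flow domain.

\textbf{Step 4: Convergence as curves.} If $U=\emptyset$, then \eqref{eq:inward} shows that $D_m$ eventually misses each $K_k$. So $\partial D_m$ shrinks to $\tgt$.

Now let $U=\Omega$ be a flow domain. We show that $f_m\to f$ uniformly in the spherical metric, which implies $D_m\to\Omega$ in $d$. Since $f$ is continuous on the closure of its domain, it suffices to prove that $f_m(w_m)\to f(w)$ whenever interior points $w_m$ tend to a boundary point $w$. We give the argument in $\bH$. In $\bD$ only the first half is needed, with radii in place of vertical lines.

Suppose that $w\in\bR$, and fix a small $y>0$. Then $f_m(\Re w_m+iy)\to f(w+iy)$, and $f_m(w_m)$ lies on the outward ray from the former point. By \eqref{eq:fjord},
\[
\limsup_{m\to\infty}|f_m(w_m)-f(w+iy)|\le C\,|f(w+iy)-f(w)|^{1/2},
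\]
with $C$ independent of $y$. Letting $y\to0$ gives $f_m(w_m)\to f(w)$.

Suppose that $w=\infty$, and that $f_m(w_m)$ stays bounded along a subsequence. By \eqref{eq:inward}, there are points $w_m'$ vertically above $w_m$ such that $f_m(w_m')$ is bounded and stays at a fixed distance from $\partial D_m$. Along a further subsequence, $f_m(w_m')$ converges to a point of $U=\Omega$. Then $w_m'$ converges in $\bH$, so $w_m$ is bounded, which is a contradiction. This proves the claim.

\textbf{Step 5: Conclusion.} Suppose that $\Omega_k\to\Omega$ in $d_0$ within $\Gamma$. By the claim, we can choose $m_k\uparrow\infty$ and $D^k\in\Gamma_{m_k}$ with $d(D^k,\Omega_k)<1/k$. The claim applied to $(D^k)$ then gives $\Omega_k\to\Omega$ in $d$. So $d$ and $d_0$ induce the same topology on $\Gamma$. As a limit of complete chains in $\fF_0$, the set $\Gamma$ is compact, connected, and totally ordered, and it contains $\Dom$ and $\emptyset$. Thus $\Gamma\in\Fol(\varphi)$.

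The claim and the compactness of the $d_0$-topology give $\sup_{D\in\Gamma_m}d(D,\Gamma)\to0$. The claim also gives $d(\Omega,\Gamma_m)\to0$ for each $\Omega\in\Gamma$, and this is uniform because $\Gamma$ is $d$-compact. Hence $\Gamma_m\to\Gamma$ in $\fF$.
\end{proof}

\subsection{Large deviations for space-filling SLE variants}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first work in $\fH\times\fF_0$. By Lemma~\ref{lem:schilder} and the compactness of $\fF_0$, the laws of $(h^\kappa,\Gamma^\kappa)$ are exponentially tight there. So every sequence of parameters tending to infinity has a subsequence along which an LDP holds, with some good rate function $\tilde I$ \cite[Lemma~4.1.23]{DZ10}. The contraction principle and the uniqueness of rate functions give
\begin{equation}\label{eq:marginal}
\min_{\Gamma\in\fF_0}\tilde I(\varphi,\Gamma)=\tfrac1{16}\,\cD(\varphi),\qquad\varphi\in H^1_0(\Dom),
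\end{equation}
and $\tilde I(\varphi,\cdot)=\infty$ for all other $\varphi$. We show that $\tilde I=I$.

\textbf{The bound $\tilde I\ge I$.} Suppose that $\tilde I(\varphi,\Gamma)<M<\infty$. Compare the LDP lower bound with \eqref{eq:likely}. For each $m$, we find $\kappa_m\ge m$ and an outcome in $E_m^{\kappa_m}$ for which $(h^{\kappa_m},\Gamma^{\kappa_m})$ is within $1/m$ of $(\varphi,\Gamma)$. Proposition~\ref{prop:limits} gives $\Gamma\in\Fol(\varphi)$. By \eqref{eq:marginal}, we get $\tilde I(\varphi,\Gamma)\ge\cD(\varphi)/16=I(\varphi,\Gamma)$.

\textbf{The bound $\tilde I\le I$.} Let $\Gamma\in\Fol(\varphi)$ and $\eps>0$, and take $\varphi'$ from Corollary~\ref{cor:opening}. By \eqref{eq:marginal}, there is $\Gamma'$ with $\tilde I(\varphi',\Gamma')=\cD(\varphi')/16$. By the previous step, $\Gamma'\in\Fol(\varphi')$, so $\Gamma'$ is within $4\eps$ of $\Gamma$. As $\eps\to0$, lower semicontinuity gives $\tilde I(\varphi,\Gamma)\le\cD(\varphi)/16$.

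The rate function does not depend on the subsequence. Hence the LDP holds in $\fH\times\fF_0$ as $\kappa\to\infty$, with good rate function $I$.

\textbf{Strengthening the topology.} Fix $\Gamma\in\Fol(\varphi)$, $\eps>0$, and $M<\infty$. There is $m$ such that for all $\kappa\ge m$, on the event $E_m^\kappa$,
\[
(h^\kappa,\Gamma^\kappa)\text{ is within $1/m$ of }(\varphi,\Gamma)\text{ in }\fH\times\fF_0
\quad\Longrightarrow\quad d_\fF(\Gamma^\kappa,\Gamma)<\eps .
\]
Indeed, a sequence of counterexamples would contradict Proposition~\ref{prop:limits}. By \eqref{eq:likely}, the hypothesis of Lemma~\ref{lem:lifting} thus holds for $X^\kappa=(h^\kappa,\Gamma^\kappa)\in\fH\times\fF_0$, for $Y^\kappa=\Gamma^\kappa\in\fF$, and for $\Psi(\varphi,\Gamma)=\Gamma$. That lemma and the contraction principle give the LDP in $\fH\times\fF$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:marginal}]
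The LDP follows by contraction. In the non-radial cases, let $\Gamma\in\Fol(\varphi)$, and let $p\in\Dom$ be a Lebesgue point of $\varphi$. By Lemma~\ref{lem:chains}(i), some leaf passes through $p$. By \eqref{eq:tangent}, every such leaf has tangent $e^{i\varphi(p)}$. So two fields with the same foliation differ by an $H^1$ function with values in $2\pi\bZ$. Such a function is constant, and in the chordal case it vanishes.
\end{proof}

\subsection{Fjord estimates}\label{sec:fjord}

\begin{proof}[Proof of Proposition~\ref{prop:fjord}]
We bound the energy of $u_t$ along all geodesics at once, and then integrate $|f_t'|$ along a ray.

\textbf{Whitney squares.} For a closed dyadic square $Q$, let $Q^*$ be the concentric square enlarged by the factor $9/8$. Call two dyadic squares adjacent if they touch and the ratio of their sides lies in $[1/4,4]$. An \emph{animal} is a finite connected set $A$ of dyadic squares in this graph, such that the squares $Q^*$ lie in $\Dom$ and cover each point at most $144$ times. The graph has bounded degree, so at most $e^{c_1n}$ animals of $n$ squares contain a given square. Every finite connected set of Whitney squares of $D_t$ is an animal, and it has all $Q^*\subset D_t$ \cite[Section~VI.1]{Ste70}.

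\textbf{A Gaussian bound.} Fix a smooth radial probability density on the unit disk, and let $\varrho_Q$ be its rescaling to radius $\mathrm{side}(Q)/16$. For an animal $A$ of $n$ squares and a distribution $h$, define
\[
Y(h):=\big((\nabla h*\varrho_Q)|_Q\big)_{Q\in A}\in\bigoplus_{Q\in A}L^2(Q;\bR^2).
\]
If $h$ is harmonic near each $Q^*$, then $\|Y(h)\|^2=\sum_Q\int_Q|\nabla h|^2$.

In all three cases, the variance of $(h^\kappa,\operatorname{div}V)$ is at most $2\pi\chi^{-2}\|V\|_{L^2}^2$ for test vector fields $V$. By bounded overlap, the centered Gaussian vector $Y(h^\kappa)$ therefore has a covariance operator of norm at most $c/\chi^2$. Its trace is at most $cn/\chi^2$, since $|Q|\,\|\varrho_Q\|_{L^2}^2$ does not depend on $Q$. Diagonalizing the covariance and using $\chi^2\ge\kappa/16$, we get $\mathbb E\exp(c_2\kappa\|Y(h^\kappa)\|^2)\le e^{c_3n}$. Hence
\[
\bP\big[\|Y(h^\kappa)\|^2\ge x\big]\le e^{-c_2\kappa x+c_3n}.
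\]

\textbf{All times at once.} Let $T$ be the first time $t\ge\tau$ at which all $Q^*$, $Q\in A$, lie in $D_t$ and $\|Y(u_t)\|^2\ge x$. On the event $T<\infty$, Lemma~\ref{lem:coupling}(iii) shows that $Y(h^\kappa)-Y(u_T)$ is conditionally symmetric given $\mathcal G_T$. For vectors $a,b$ in a Hilbert space, one of $\|a\pm b\|$ is at least $\|a\|$. So $\|Y(h^\kappa)\|^2\ge x$ with conditional probability at least $1/2$, and
\begin{equation}\label{eq:levy}
\bP[T<\infty]\le2\,e^{-c_2\kappa x+c_3n}.
\end{equation}

Apply \eqref{eq:levy} to each animal of $n$ squares that contains a square of side $2^{-j}$, $j\ge0$, meeting $K_k$, with
\[
x=\frac M{c_2}+\frac{c_4(n+j)}\kappa .
\]
There are at most $c\,k^24^je^{c_1n}$ such animals. For $c_4$ large enough, the sum of the probabilities over all $n$ and $j$ is at most $c\,k^2e^{-M\kappa}$. From now on we work outside the union of these events.

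\textbf{Variation along a ray.} Let $t\ge\tau$, and let $z\in K_k\cap D_t$ with $\delta:=\delta_t(z)\le1$. Let $\sigma$ be the initial segment of the outward ray from $z$ of hyperbolic length $\ell$, and put $\Lambda:=1+\ell+\log(1/\delta)$. The Whitney squares meeting $N(\sigma)$ form an animal. By the Koebe theorem, it has $n\le c(1+\ell)$ squares, and the square containing $z$ has side $2^{-j}$ with $0\le j\le c(1+\log(1/\delta))$. Therefore
\[
\int_{N(\sigma)}|\nabla u_t|^2\le\frac M{c_2}+\frac{c\,\Lambda}\kappa .
\]
By \eqref{eq:geodesic} and Lemma~\ref{lem:coupling}(i), once $\kappa$ exceeds a universal constant,
\begin{equation}\label{eq:variation}
\int_\sigma|\nabla\omega_t|\,|dz|\le c\,(M\Lambda)^{1/2}+c\,\kappa^{-1/2}\Lambda\le\frac\Lambda2+C(M).
\end{equation}

\textbf{Non-radial cases.} Write $z=f_t(x+iy)$, so that $\sigma$ ends at $f_t(x+iye^{-\ell})$. The left side of \eqref{eq:variation} bounds the variation of $\log|f_t'|$ between these two points. Since $y|f_t'(x+iy)|\le2\delta$, the Euclidean speed of the ray with respect to $\ell$ is
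\[
ye^{-\ell}\,|f_t'(x+iye^{-\ell})|\le2\delta\,e^{-\ell}e^{\Lambda/2+C(M)}\le C'(M)\,\delta^{1/2}e^{-\ell/2}.
\]
Integrating over $\ell\ge0$ gives \eqref{eq:fjord}.

\textbf{Radial case.} Write $z=f_t(w)$, and let $\sigma$ end at $f_t(w')$. Now \eqref{eq:variation} bounds the variation of $\log|wf_t'/f_t|$. Since $|w|\le|w'|$, $|f_t(w')|\le1$, and $|z|\ge1/k$, we get $|f_t'(w')|\le k\,|f_t'(w)|\,e^{\Lambda/2+C(M)}$. Moreover, $1-|w'|^2\le4e^{-\ell}(1-|w|^2)$ and $(1-|w|^2)|f_t'(w)|\le4\delta$. The speed $\frac12(1-|w'|^2)|f_t'(w')|$ is thus at most $C(M,k)\,\delta^{1/2}e^{-\ell/2}$, and we integrate as before.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Large deviations for flow lines of all angles}

Except in the proof of Corollary~\ref{cor:energies}(i), we work in the whole-plane case.

\subsection{Uniqueness for all but countably many angles}

\begin{lem}\label{lem:stability}
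Let $\varphi\in H^1(\Chat)$.
\begin{enumerate}[(i)]
\item The set $\Fol(\varphi)$ is non-empty. If $\varphi_n\to\varphi$ in $H^1$ and $\Gamma_n\in\Fol(\varphi_n)$, then a subsequence of $\Gamma_n$ converges in $\fF$ to an element of $\Fol(\varphi)$.
\item If $\varphi\in C^\infty(\Chat)$, then $\Fol(\varphi)$ has a single element $\Gamma[\varphi]$.
\item For each $\Gamma\in\Fol(\varphi)$, there are $\varphi_n\in C^\infty(\Chat)$ with $\varphi_n\to\varphi$ in $H^1$ and $\Gamma[\varphi_n]\to\Gamma$ in $\fF$.
\item Every flow domain of $\varphi$ belongs to some foliation of $\varphi$.
\end{enumerate}
\end{lem}

\begin{proof}
Item (i) follows from \eqref{eq:marginal} and the goodness of $I$. For smooth $\varphi$, Lemmas~\ref{lem:chains}(i) and \ref{lem:geometry}(ii) show that every foliation contains every flow domain, which gives (ii).

For (iii), take $\varphi'$ from Corollary~\ref{cor:opening}. By (i), the foliation of any smooth field close enough to $\varphi'$ in $H^1$ is within $5\eps$ of $\Gamma$ in $\fF_0$. Letting $\eps\to0$ gives convergence in $\fF_0$, and (i) improves this to convergence in $\fF$. For (iv), apply Lemma~\ref{lem:opening} with $n=1$, let $\eps\to0$, and use (i).
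\end{proof}

The next proof uses a connectedness argument of the kind found in Kneser's theorem on solution funnels of differential equations.

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
We claim that if a field has two distinct foliations, then two distinct rational points lie on the boundary of one of its flow domains. This implies the theorem. Indeed, by Lemma~\ref{lem:geometry}(iii), a given pair of points lies on the boundary of a flow domain of $\varphi+\theta$ for at most one $\theta$ modulo $\pi$.

Let $\Gamma\ne\Gamma'$ be foliations of $\varphi$. By Lemma~\ref{lem:chains}(ii), there are $\Omega\in\Gamma$ and $\Omega'\in\Gamma'$ with neither containing the other. These are Jordan domains, so there are rational points $z\in\Omega\setminus\overline{\Omega'}$ and $z'\in\Omega'\setminus\overline\Omega$.

Call a complete chain \emph{positive} if it has an element $U$ with $z\in U$ and $z'\notin\overline U$. Call it \emph{negative} if the same holds with $z$ and $z'$ exchanged, and \emph{neutral} otherwise. The first two conditions are open in $\fF$ and exclude each other. The chain $\Gamma$ is positive and $\Gamma'$ is negative.

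A neutral chain has an element with both $z$ and $z'$ on its boundary. Otherwise it would be covered by two non-empty open sets: the elements containing one of the two points, and those whose closure misses one of them. Neutrality makes these sets disjoint, which contradicts connectedness.

By Lemma~\ref{lem:stability}(iii), there are smooth $\varphi_n,\varphi_n'\to\varphi$ such that $\Gamma[\varphi_n]$ is positive and $\Gamma[\varphi_n']$ is negative. By items (i) and (ii) of that lemma, the path
\[
s\mapsto\Gamma[(1-s)\varphi_n+s\varphi_n'],\qquad s\in[0,1],
\]
is continuous. It therefore passes through a neutral chain. A subsequential limit of these chains is a neutral foliation of $\varphi$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:angles}]
We apply Lemma~\ref{lem:lifting} with $X^\kappa=h^\kappa$, $Y^\kappa=(\Gamma_\theta^\kappa)_\theta$, and $\Psi(\varphi)=(\Gamma[\varphi+\theta])_\theta$. By Lemma~\ref{lem:stability}(i), the map $\theta\mapsto\Gamma[\varphi+\theta]$ is continuous on the co-countable set where it is defined. So $\Psi(\varphi)\in L^0(\fF)$.

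Fix $\varphi\in H^1(\Chat)$ and $\eps>0$. Choose a compact set $\Theta$ of angles at which the foliation is unique, with complement of measure less than $\eps$. For $r>0$, let $F_r$ be the set of $(\phi,\Gamma)\in\fH\times\fF$ such that, for some $\theta\in\Theta$,
\[
\dist_\fH(\phi,\varphi+\theta)\le r
\qquad\text{and}\qquad
d_\fF(\Gamma,\Gamma[\varphi+\theta])\ge\eps .
\]
These sets are closed and nested, and $I=\infty$ on their intersection. Since $I$ is good, $\inf_{F_r}I\to\infty$ as $r\to0$.

Let $\lambda$ be the measure of the set of $\theta\in\Theta$ with $d_\fF(\Gamma^\kappa_\theta,\Gamma[\varphi+\theta])\ge\eps$. Each pair $(h^\kappa+\theta,\Gamma^\kappa_\theta)$ has the law of $(h^\kappa,\Gamma^\kappa)$. So Markov's inequality and Fubini's theorem give
\[
\bP\big[h^\kappa\in B(\varphi,r),\ \lambda\ge\eps\big]\le\frac{2\pi}\eps\,\bP\big[(h^\kappa,\Gamma^\kappa)\in F_r\big].
\]
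By Theorem~\ref{thm:main}, the exponential rate of the right side tends to $-\infty$ as $r\to0$. When $\lambda<\eps$, the distance from $Y^\kappa$ to $\Psi(\varphi)$ is at most $c\,\eps$, because $d_\fF$ is bounded. This verifies \eqref{eq:quasi}.
\end{proof}

\subsection{The Loewner--Kufarev and Loewner energies}

\begin{proof}[Proof of Corollary~\ref{cor:energies}]
\textbf{(i) Radial case.} The complete chains form a closed subset of $\fF$, so the LDP of Corollary~\ref{cor:marginal} restricts to them. On a complete chain, the conformal radius is continuous and strictly monotone. The chain thus corresponds to a unique normalized Loewner chain $(f_t)_{t\ge0}$. This correspondence is injective. By the kernel theorem, it is continuous for locally uniform convergence on $[0,\infty)\times\bD$.

By \cite{APW20}, the radial $\SLE_\kappa$ Loewner chains on $[0,T]$ satisfy an LDP in that topology, with the energy $S$ truncated at time $T$ as rate function. By the Dawson--G\"artner theorem \cite[Theorem~4.6.1]{DZ10}, the full chains satisfy an LDP with rate function $S$. The contraction principle and the uniqueness of rate functions give $J(\Gamma)=S(\rho)$.

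\textbf{(ii) Whole-plane case.} Let $\Omega_*:=\Chat\setminus\overline\Omega$. We first show that if $\Omega\in\Gamma\in\Fol(\varphi)$, then $\Omega_*$ is a flow domain of $\varphi+\pi$. For smooth $\varphi$ this holds because the leaves of $\Gamma[\varphi+\pi]$ are the same integral curves, traversed backwards. In general, take $\Omega_n\in\Gamma[\varphi_n]$ converging to $\Omega$, using Lemma~\ref{lem:stability}(iii). By Lemma~\ref{lem:stability}(i), a subsequence of $(\Omega_n)_*$ converges to a flow domain of $\varphi+\pi$. This limit is disjoint from $\Omega$ and has the same boundary, so it equals $\Omega_*$.

Harmonic functions of finite energy on a domain are orthogonal to $H^1_0$ of that domain. Applying this on both sides of $\partial\Omega$, we obtain
\[
\cD(\varphi)\ge\frac1\pi\int_\Omega|\nabla\omega_\Omega|^2+\frac1\pi\int_{\Omega_*}|\nabla\omega_{\Omega_*}|^2=I^L(\partial\Omega).
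\]

Conversely, suppose that $I^L(\partial\Omega)<\infty$. Then $\partial\Omega$ is a quasicircle \cite{RW21}, and it has zero area. By quasiconformal reflection, $\omega_\Omega$ extends to a function $\varphi\in H^1(\Chat)$. After subtracting an element of $H^1_0(\Omega_*)$, we may take $\varphi$ to be harmonic in $\Omega_*$. Now $\Omega$ is a flow domain of $\varphi$, so it belongs to a foliation by Lemma~\ref{lem:stability}(iv). By the first paragraph, $\varphi+\pi-\omega_{\Omega_*}$ lies in $H^1_0(\Omega_*)$ for a suitable branch. Being harmonic, it vanishes. Hence $\cD(\varphi)=I^L(\partial\Omega)$.
\end{proof}

\appendix
\section{Lifting an LDP}

The following lemma is a version of Azencott's quasi-continuity method \cite{Aze80}. It serves the same purpose as the generalized contraction principle in \cite{AP25}.

\begin{lem}\label{lem:lifting}
Let $X^\kappa$ and $Y^\kappa$ be random variables in separable metric spaces. Suppose that $X^\kappa$ satisfies an LDP with good rate function $I_0$. Let $\Psi$ be a map defined on $\{I_0<\infty\}$ such that, for every $x$ in this set and every $\eps>0$,
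\begin{equation}\label{eq:quasi}
\lim_{r\to0}\,\limsup_{\kappa\to\infty}\tfrac1\kappa\log\bP\big[X^\kappa\in B(x,r),\ Y^\kappa\notin B(\Psi(x),\eps)\big]=-\infty .
\end{equation}
Then $(X^\kappa,Y^\kappa)$ satisfies an LDP whose good rate function $I_1(x,y)$ equals $I_0(x)$ if $y=\Psi(x)$, and $+\infty$ otherwise.
\end{lem}

\begin{proof}
For small $r$, the event in \eqref{eq:quasi} is exponentially negligible compared with $\{X^\kappa\in B(x,r)\}$. This gives the lower bound on every neighborhood of $(x,\Psi(x))$.

Suppose that $x_n\to x$ with $I_0(x_n)\le a$, and that $\Psi(x_n)$ stays at distance more than $\eps$ from $\Psi(x)$. For every $r$, the lower bound at $(x_n,\Psi(x_n))$ with $n$ large shows that the $\limsup$ in \eqref{eq:quasi} is at least $-a$. This is a contradiction. So $\Psi$ is continuous on the level sets of $I_0$, and the level sets of $I_1$ are compact.

Finally, let $F$ be closed and $a<\inf_FI_1$. For each $x$ with $I_0(x)\le a$, choose $r,\eps>0$ such that $B(x,r)\times B(\Psi(x),\eps)$ misses $F$ and the $\limsup$ in \eqref{eq:quasi} is at most $-a$. Finitely many of the balls $B(x,r)$ cover $\{I_0\le a\}$. If $(X^\kappa,Y^\kappa)\in F$, then either $X^\kappa$ lies outside these balls, or one of the finitely many corresponding events in \eqref{eq:quasi} occurs. Each possibility has exponential rate at most $-a$, which gives the upper bound.
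\end{proof}

\end{document}
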